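\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath,amsthm}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\m}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\hf}{\frac12}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ord}{\operatorname{ord}}
\begin{document}
\title{The Non-Metaplectic Unitary Dual of the Universal Covering of the Symplectic Group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We classify, for every $n$, the irreducible unitary representations of the universal covering of $Sp(n,\R)$ that do not factor through the metaplectic group.
\end{abstract}

\section{Introduction}
Write $G_n$ for the simply connected group with Lie algebra $\mathfrak{sp}(n,\R)$. The inverse image of $U(n)$ in $G_n$ is
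$$\{(x,g)\in \R\times U(n)\mid e^{2\pi i x}=\det g\},$$
and the kernel of the covering is $\Z$. As in \cite{he1}, a representation has class $\kappa$ when $x\in\Z$ acts by $e^{2\pi i\kappa x}$. The classes $0$ and $\hf$ make up the representations of the metaplectic group, and we do not treat them. We fix any other class:
$$0<\kappa<1,\qquad \kappa\ne\tfrac12 .$$
Twisting by the character $e^{2\pi i\kappa x}$ turns a representation $\tau$ of $GL(d,\R)$ into one of its inverse image. For $\pi$ of class $\kappa$ on $G_n$, normalized parabolic induction then gives a representation $\tau\rtimes\pi$ of $G_{d+n}$. Put $\nu=|\det|$, and let $\one$ be the character of class $\kappa$ of $G_0=\Z$.

Sahi \cite{sahi} found the complementary series $\nu^t\chi\rtimes\one$, where $\chi$ is a character. He studied their restrictions in \cite{he1} and used them to build further complementary series in \cite{he2}. The problem behind this work is to find all unitary representations of class $\kappa$. We solve it here.

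Every irreducible unitary representation is irreducibly and unitarily induced from one of a general linear group and one of some $G_m$ with real infinitesimal character (\cite[Theorem 16.10]{knapp}). The first factor is known by \cite{vogan}. So we assume from now on that infinitesimal characters are real. We call their entries \emph{coordinates}.

Consider the characters $1$ and $\sgn$ of $\R^\times$, and the discrete series $D_a$ of $GL(2,\R)$ with coordinates $\pm a/2$, $a\geq1$. Make them the vertices of a graph by joining $1$ and $\sgn$ to $D_1$, and $D_a$ to $D_{a+1}$. Put $a(1)=a(\sgn)=0$ and $a(D_a)=a$. For a vertex $\delta$, let $u(\delta,b)$ be the Speh representation, the Langlands quotient of $\nu^{(b-1)/2}\delta\times\cdots\times\nu^{-(b-1)/2}\delta$. A \emph{site} is a triple
$$j=(\delta,b,s),\qquad b\geq1,\quad 0\le s\le\tfrac12,$$
and its size is $|j|=a(\delta)+b$. Let $X_j$ be the operator $\pi\mapsto\nu^su(\delta,b)\rtimes\pi$ on virtual characters. A \emph{monomial} is a finite product $X^m=\prod X_j^{m(j)}$ with $m(j)\in\Z$, where $m(j)\in\{0,1\}$ if $s=\hf$.

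Given an irreducible $\pi$, choose $N\geq2$ so that its coordinates have absolute value less than $(N-1)/2$. Put
$$W=\{x\in\kappa+\Z\mid |x|<N/2\}.$$
In Section 6 we give the Langlands parameters of $2^N$ irreducible representations $v_S$, $S\subset W$. We show that the character of $\pi$ has a unique \emph{Laurent expansion}
$$\pi=\sum c_{m,S}\,X^m v_S,\qquad c_{m,S}\in\Z_{\geq0}.$$
We say that $\pi$ has a \emph{pole} of order $r>0$ at $j$ if the least $m(j)$ that occurs is $-r$.

\begin{thm}\label{main}
The representation $\pi$ is unitary if and only if the following hold for every $m$ in its expansion and every site $(\delta,b,s)$ of size less than $N$:
\begin{enumerate}
\item[(i)] $m(\delta,b,s)\geq-1$;
\item[(ii)] if $m(\delta,b,s)=-1$, then $\sum_{t>s}m(\delta,b,t)$ is even.
\end{enumerate}
\end{thm}

Theorem \ref{glue} constructs all the irreducible representations satisfying (i), with their expansions and Langlands parameters, by an elementary recursion on sums of monomials. So the classification needs neither signatures nor Kazhdan--Lusztig polynomials. Here are two special cases. The second gives the exact length of the induced complementary series in the range $t<\hf$, for any unitary $\pi$.

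\begin{cor}\label{intro}
If the coordinates of $\pi$ lie in $\pm(\kappa+\Z)$, then $\pi$ is unitary if and only if its poles are simple. If $\pi$ is any irreducible unitary representation and $N$ is large, then for all but finitely many $t\in(0,\hf)$, $\nu^tu(\delta,b)\rtimes\pi$ is unitary if and only if $\pi$ has no pole at a site $(\delta,b,s)$ with $s<t$.
\end{cor}

Several ideas come from earlier work. Testing unitarity by inducing with Speh representations is Tadi\'c's method for $GL(n)$ \cite{tadic}; Atobe and M\'inguez used it for $p$-adic classical groups \cite{am}. Treating the $X_j$ as cluster variables follows Fomin--Zelevinsky \cite{fz} and Hernandez--Leclerc \cite{hel}. Section 2 adapts an argument of Kang, Kashiwara, Kim and Oh \cite{kkko}, which Lapid and M\'inguez applied to $p$-adic $GL(n)$ \cite{lm}. Parity conditions like (ii) appear for linear groups in \cite{barbasch,lmt,am,hjllz}.

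\section{A Lemma on Intertwining Operators}
Representations are Harish-Chandra modules of finite length. We use their standard theory \cite{knapp}. For rational $\kappa$ everything takes place on a finite covering; for infinite center see \cite{wolf,hw}.

A \emph{line} is a coset $\ell$ of $\Z$ in $\R$. A representation of $GL(d,\R)$ lies on $\ell$ if its coordinates do. Put $\sigma^\vee(g)=\sigma({}^tg^{-1})$. Let
$$M(z):\nu^z\sigma\rtimes\pi\to\nu^{-z}\sigma^\vee\rtimes\pi$$
be the standard intertwining operator, and $M'(z)$ the one in the opposite direction. They are functorial in $\sigma$ and $\pi$. For irreducible $\sigma$ and $\pi$, $M'M=\mu(z)^{-1}$ is a scalar. Taking orders of vanishing at $z=0$, put
$$\Lambda^-=\ord\mu+2\ord M,\qquad \Lambda^+=-\ord\mu-2\ord M',\qquad I(\sigma,\pi)=[\Lambda^-,\Lambda^+].$$
This interval is a point exactly when the leading coefficient of $M$ is invertible. Define $I(\sigma,\tau)$ in the same way from $\nu^z\sigma\times\tau\to\tau\times\nu^z\sigma$.

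The last operator is holomorphic and invertible at $0$ if $\sigma$ and $\tau$ lie on different lines. Let $\sigma$ lie on $\ell$, and let $\pi'$ be a constituent of $\tau\rtimes\pi$. Factoring $M$ gives
\begin{equation}\label{int}
\begin{array}{ll}
I(\sigma,\pi')\subset I(\sigma,\pi)&\text{if $\tau$ has no coordinate in $\pm\ell$},\\
I(\sigma,\pi')\subset I(\sigma,\tau)+I(\sigma,\pi)&\text{if $\tau$ lies on $\ell$ and $\ell\neq-\ell$}.
\end{array}
\end{equation}

\begin{lem}\label{head}
Let $\sigma$ lie on $\ell\ne-\ell$, and let $\sigma\times\sigma$ and $\pi$ be irreducible. The images $\pi^-$ and $\pi^+$ of the leading coefficients of $M$ and $M'$ are irreducible, and each determines $\pi$. Moreover $\Lambda^\pm(\sigma,\pi^\pm)=\Lambda^\pm(\sigma,\pi)$. The composition factors of $\sigma\rtimes\pi$ other than one copy of $\pi^-$ have larger $\Lambda^-$. Those other than one copy of $\pi^+$ have smaller $\Lambda^+$.
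\end{lem}
Proof: First let $\pi$ have finite length, and let $\iota:\sigma\times\sigma^\vee\rtimes\pi\to\sigma^\vee\times\sigma\rtimes\pi$ be the standard isomorphism. Let $Y\subset\sigma^\vee\rtimes\pi$ and $Y'\subset\sigma\rtimes\pi$ be submodules, and let $\pi_Y\subset\pi$ be the least submodule with $Y\subset\sigma^\vee\rtimes\pi_Y$. We claim that
\begin{equation}\label{key}
\iota(\sigma\rtimes Y)\subset\sigma^\vee\rtimes Y'\quad\Longrightarrow\quad\sigma\rtimes\pi_Y\subset Y'.
\end{equation}
Pass to closures in the spaces of smooth sections. We have $(\iota f)(h)=\int_Uf(wuh)\,du$, where $w$ exchanges the two $GL(d)$ blocks and $U$ is the unipotent radical between them. Let $h$ range over the unipotent group $\bar N\subset G_{d+n}$ that parametrizes the open cell for $\sigma\rtimes\pi$.

The map $(u,h)\mapsto wuh$ embeds $U\times\bar N$ as a closed submanifold of a translate of the open cell for $\sigma\rtimes Y$. So we can choose $f$, compactly supported in that translate, with $f(wuh)=\phi_1(u)\phi(h)\,\xi\otimes y$. Here $\phi_1,\phi$ are any test functions, $\xi\in\sigma$ and $y\in Y$. Applying linear forms on $\sigma^\vee$, we find that the closure of $Y'$ contains all $\sigma\otimes\pi_Y$-valued sections supported in the open cell. Their translates span $\sigma\rtimes\pi_Y$. This proves (\ref{key}).

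Now let $\pi$ be irreducible, and let $r$ be the leading coefficient of $M$. The operator $M$ for the pair $(\sigma,\sigma^\vee\rtimes\pi)$ has three factors. The last acts on the irreducible $\sigma^\vee\times\sigma^\vee$. Its leading coefficient is a scalar, and its interval is $\{0\}$ by symmetry. So this pair has the same $\Lambda^-$ as $(\sigma,\pi)$, and its leading coefficient is $\tilde r=(1\rtimes r)\iota$ up to a scalar.

By functoriality $\tilde r$ maps $\sigma\rtimes Y$ into $\sigma^\vee\rtimes Y$. Take $Y'=r^{-1}(Y)$ in (\ref{key}). Then every nonzero $Y$ contains $\pi^-$, so $\pi^-$ is irreducible. Taking $Y'=\ker r$ shows that $\tilde r\neq0$ on $\sigma\rtimes\pi^-$. On the other hand, $\tilde r$ induces zero for the quotient of $\sigma^\vee\rtimes\pi$ by $\pi^-$. This gives the statements on $\Lambda^-$.

Suppose that $\pi_1^-\cong\pi_2^-\cong Y$ and $\pi_1\not\cong\pi_2$. Let $q_i:\sigma\rtimes\pi_i\to Y$ be the surjections. The two maps $\tilde r$ restrict to nonzero multiples of the leading coefficient for $(\sigma,Y)$, and we scale them to agree. Apply (\ref{key}) to $\pi_1\oplus\pi_2$, with $Y$ embedded diagonally and $Y'=\ker(q_1-q_2)$. We get $q_1=q_2=0$, which is absurd. The statements on $\pi^+$ follow on replacing $\sigma$ by $\sigma^\vee$. $\Box$

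\medskip
Call $\pi$ \emph{$\sigma$-stable} if $\sigma\rtimes\pi$ is irreducible. On virtual characters we write induction as multiplication.

\begin{cor}\label{stable} Let $\sigma$ be as in Lemma \ref{head}.
\begin{enumerate}
\item[(a)] $\pi$ is $\sigma$-stable if and only if $I(\sigma,\pi)$ is a point. Otherwise every constituent of $\sigma\rtimes\pi$ has a shorter interval. If $I(\sigma,\pi)$ has length $2$, then $\sigma\pi=\pi^-+\pi^+$.
\item[(b)] A virtual character $P$ is irreducible if $\sigma P$ is irreducible and $\sigma$-stable. The same holds if $\sigma P=\pi_1+\pi_2$, where the $\pi_i$ are irreducible with intervals $\{\lambda\}$ and $\{\lambda+2\}$, and $\pi_1$ is not divisible by $\sigma$.
\end{enumerate}
\end{cor}
Proof: If $\pi^-\cong\pi^+$, multiplicity one shows that the two leading coefficients have nonzero product, so the interval is a point. If its length is $2$, the normalized operators have product $z$ times a unit. On each finite dimensional isotypic space, the kernel of one leading coefficient is then the image of the other. With the lemma this gives (a).

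For (b), write $P=\sum a_i\rho_i$. The terms $\rho_i^-$ with least $\Lambda^-$ cannot cancel in $\sigma P$, nor can the $\rho_i^+$ with greatest $\Lambda^+$. In the first case all $\rho_i$ are therefore $\sigma$-stable, and the claim follows. In the second, some $\rho_i$ has $\rho_i^-=\pi_1$. It is not $\sigma$-stable, so $\rho_i^+=\pi_2$ and $P=\rho_i$. $\Box$

\section{Standard Modules and Speh Representations}
The unitary dual of $G_1$ is due to Puk\'anszky \cite{puk}, and $G_2$ was treated by Angelopoulos \cite{ang}. For general $n$, the classifications we know of concern particular families: highest weight modules \cite{ehw} and degenerate principal series \cite{sahi}. There are also general unitarity tests for real groups, through signature characters \cite{altv} and Hodge filtrations \cite{dv}. We do not use these tests.

A \emph{segment} is a representation $\Delta=\nu^x\delta$. Its exponent is $x$, its \emph{height} is $|x|$, and its norm is $x^2\deg\delta$, where $\deg\delta$ is $1$ or $2$. We also write $D(x,x')$ for the segment with two coordinates $x>x'$. For a multiset $\m$ of segments, let $\lambda(\m)$ be their product in decreasing order of exponents, and $L(\m)$ its Langlands quotient. Put $u(\delta,0)=1$. We use four known facts about $GL(d,\R)$, where $u=u(\delta,b)$.
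\begin{enumerate}
\item[(G1)] $\nu^su\times\nu^{-s}u$ is unitary for $0\le s<\hf$, and not unitary for $\hf<s<1$ (\cite{vogan}).
\item[(G2)] $\nu^{1/2}u\times\nu^{-1/2}u$ has the two constituents $u(\delta,b+1)\times u(\delta,b-1)$ and $\prod_{\delta'\sim\delta}u(\delta',b)$ (\cite{br}).
\item[(G3)] $u\times\nu^x\delta'$ is irreducible if $2|x|<b+1+{\rm dist}(\delta,\delta')$ (\cite[I.9]{mw}, and \cite{hl} for two characters).
\item[(G4)] In a product of two segments, the constituents other than the Langlands quotient have all their exponents strictly between the two given ones (\cite{speh}).
\end{enumerate}

Call a number or a segment \emph{special} if it lies on $\pm(\kappa+\Z)$. A nonspecial line $\ell\neq-\ell$ is \emph{generic}. The relative discrete series of class $\kappa$ are the $D_S$, whose Harish-Chandra parameters are the finite sets $S\subset\kappa+\Z$. Up to constants, the Plancherel factors of $\nu^x\chi\rtimes\one$ and $\nu^x\chi\times\chi'$ are
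\begin{equation}\label{pl}
\frac{x\sin\pi x}{\cos\pi x+\chi(-1)\cos\pi\kappa},\qquad x\Big(\tan\frac{\pi x}2\Big)^{\chi\chi'(-1)}.
\end{equation}
All others are products of these. The module $\nu^x\chi\rtimes\one$ is reducible exactly at the poles of the first function.

Since $2\kappa\notin\Z$, (\ref{pl}) shows that the factor of $\nu^x\delta\rtimes D_S$ vanishes at $x=0$ for every $\delta$. Hence all $R$-groups are trivial. The irreducible representations are therefore the Langlands quotients $L(\m;S)$ of $\lambda(\m)\rtimes D_S$, with exponents $\geq0$. Each is Hermitian. The other constituents of a standard module have smaller total norm and no greater height.

Let $\A$ be the polynomial ring over $\Z$ in the segments, with $\Delta$ identified with $\Delta^\vee$. The group $\K$ of virtual characters of all the $G_n$ is thus the free $\A$-module on the $D_S$.

\begin{lem}\label{transp}
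Let $\m$ lie on $\ell\ne-\ell$. If $\Delta\rtimes\pi$ is irreducible for each $\Delta\in\m$, then so is $L(\m)\rtimes\pi$. This applies when $\ell$ is generic and the irreducible $\pi$ has no coordinate in $\pm\ell$.
\end{lem}
Proof: Let $\Delta$ have the largest exponent in $\m$, and put $\tau=L(\m-\Delta)$. By induction $\tau\rtimes\pi$ is irreducible. The leading coefficient for $(\Delta,\tau\rtimes\pi)$ is induced from $\Delta\times\tau\to\tau\times\Delta$, followed by isomorphisms. Its image is $L(\m)\rtimes\pi$, and Lemma \ref{head} applies. In the generic case, all rank one factors of $M$ on a principal series are invertible. $\Box$

\medskip
A \emph{core} is an irreducible $\pi_0$ whose coordinates are all special. For nonspecial $\m$, the module $\lambda(\m)\rtimes\pi_0$ is a quotient of a standard module. Call its Langlands quotient $L(\m;\pi_0)$. Every irreducible representation has this form. In Sections 3 and 5, heights refer to $\m$ only.

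\begin{lem}\label{core}
Let $\Delta$ be nonspecial of height $y>0$, and let $\m$ have heights $\le y$. Every constituent of $\Delta\rtimes L(\m;\pi_0)$ other than $L(\Delta+\m;\pi_0)$ is of the form $L(\m';\pi_0)$, where $\m'$ has heights $\le y$ and its part of height $y$ is contained in $\m$.
\end{lem}
Proof: If $\Delta\rtimes\one$ is irreducible, the leading coefficient for $(\Delta,\pi_0)$ is invertible, by (\ref{int}). Otherwise a comparison of coordinates and norms gives $\Delta=D(x,x')$ with $x'>0$ and $x+x'\in\Z$. Embed $\Delta$ in $\nu^x\chi\times\nu^{x'}\chi'$. Only the middle of the three factors of $M$ can be singular. So the kernel of the leading coefficient is a subquotient of $D(x,-x')\rtimes\pi_0$, which has smaller height.

Embed $L(\m;\pi_0)$ in $\Delta_1^\vee\times\cdots\times\Delta_k^\vee\rtimes\pi_0$. Move $\Delta$ to the right, replace it by $\Delta^\vee$, and move it back. The product of the leading coefficients restricts to a map $\Delta\rtimes L(\m;\pi_0)\to\Delta^\vee\rtimes L(\m;\pi_0)$. Its image is zero or the Langlands quotient. So every other constituent lies in the kernel of one step. By (G4) and the first paragraph, it occurs in a product where $\Delta$, or a pair $\Delta,\Delta_i$, is replaced by segments of height $<y$. Now use induction on the rank and the norm. The case of height zero is immediate, since a self-dual quotient of a standard module is irreducible. $\Box$

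\medskip
The same proof applies to $\Delta\times L(\m)$ on $GL(d,\R)$. If $\Delta$ has exponent $y$ and $\m$ has heights $<y$, then all constituents but $L(\Delta+\m)$ have heights $<y$.

\section{The Laurent Model}
We regard $X_j$ as an element of $\A$. For $j=(\delta,b,s)$, let $X_j'$ be the class of $\nu^{1-s}u(\delta,b)$, and put
$$V_j=X_{\delta,b+1,\hf-s}\,X_{\delta,b-1,\hf-s},\qquad H_j=\prod_{\delta'\sim\delta}X_{\delta',b,\hf-s}.$$
By (G2),
\begin{equation}\label{ex}
X_jX_j'=V_j+H_j .
\end{equation}
If $s=\hf$, we call $X_j$ an \emph{end variable}. Then $X_j'=X_j$, and (\ref{ex}) removes squares of end variables. So a product of monomials is a sum of monomials.

The following notation is used throughout. For $\Delta=\nu^y\delta$ with $y>0$, write $y=\frac{b+1}2-s$ with $b\geq0$ and $0\le s<\hf$. Put $j=(\delta,b,s)$, $y_j=y$ and
$$\sigma=X_j,\quad B=X_{\delta,b-1,\hf-s},\quad C=X_{\delta,b+1,\hf-s},\quad E=X_{\delta,b+2,s},\quad H'=\prod_{\delta'\sim\delta}X_{\delta',b+1,s}.$$
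If $b=0$, then $\sigma=1$, $B$ is not used, and nothing has a pole at $j$. Let $\A_{<y}$ be generated by the segments of height $<y$, and $\A_\Delta$ by those of height $\le y$ other than $\Delta$. The remark after Lemma \ref{core} and (\ref{ex}) give
\begin{equation}\label{tri}
\sigma\Delta=C+C',\qquad B\Delta=X_j'+Q,\qquad BC'=H_j+\sigma Q,\qquad C',Q\in\A_{<y}.
\end{equation}
When $s=0$ we also have
\begin{equation}\label{quad}
C^2=\sigma E+H',\qquad E=\sigma\Delta^2-2C'\Delta+E_0,\qquad \sigma E_0=C'^2-H',\qquad E_0\in\A_{<y}.
\end{equation}
If $s>0$, put $Z=C$ and $T_k=C^k$. If $s=0$, put $Z=E$, $T_{2k}=E^k$ and $T_{2k+1}=E^kC$. Then $T_k$ has degree $k$ in $\Delta$.

\begin{lem}\label{laurent}
The $X_j$ are distinct primes of $\A$. Every element of $\A$ is a unique integral combination of monomials. The elements of $\A_\Delta$ have no pole at $j$, and their expansions involve neither $C$ nor $Z$.
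\end{lem}
Proof: Only finitely many lines are involved at a time, so we may induct on the height. The segments of height $0$ are the $X_{\delta,1,0}$.

Let $b\geq1$. If $\sigma$ divided $C$, it would divide $H_j$, which is a product of other primes. So $C=\sigma\Delta-C'$ is primitive and linear in $\Delta$, hence prime. For $s=0$, $E$ is primitive and quadratic, and its discriminant $4H'$ is not a square. So $E$ is prime. Both conclusions also hold for $b=0$.

The formula $\Delta=(C+C')/\sigma$ gives the existence of expansions and the last assertion. Distinct monomials have distinct leading terms, in a lexicographic order refining the height. This gives uniqueness. $\Box$

\medskip
The proof shows that an expansion introduces no coordinates of larger absolute value. If $P$ has no pole at $j$, let $\overline P$ be the sum of its terms with $m(j)=0$. We multiply such sums modulo $X_j$. If $P\in\A$ and $\overline P=0$, then $X_j$ divides $P$ in $\A$, since it is prime to the denominators.

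Define the \emph{flip} $f_j$ to be multiplication by $\overline{H_j}/\overline{V_j}$. It permutes the monomials with $m(j)=0$. For $s>0$ it lowers the exponent of $C$ by one. For $s=0$, (\ref{ex}) shows that $V_j^2$ and $H_j^2$ reduce to the same monomial. So in this case $f_j$ is an involution that exchanges the exponents $0$ and $1$ of $C$.

\begin{lem}\label{pole}
Let $P\in\A_\Delta[\Delta]$. If $P$ has no pole at $j$, then $P\in\sum_kT_k\A_\Delta$. If it has a pole of order $r$, then $P\in\sum_{i\le r}\A_\Delta[Z]\Delta^i$.
\end{lem}
Proof: The case $b=0$ is clear. Write $P=\sum_{i\le k}p_i\Delta^i$ with $p_i\in\A_\Delta[Z]$, and suppose that $k$ exceeds the order of the pole. Then $p_k(C+C')^k\equiv0$ modulo $X_j$. For $s>0$ this forces $\overline{p_k}=0$. For $s=0$ it does too, because $(C+C')^k\equiv(2C')^{k-1}(C+C')$ and $\overline{C'}$ is a unit, by (\ref{quad}). So $\sigma$ divides $p_k$.

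We can now lower $k$, using (\ref{tri}) if $s>0$ and (\ref{quad}) if $s=0$ and $k\geq2$. If $s=0$ and $k=1$, then (\ref{tri}) gives the first assertion. $\Box$

\section{Laurent Model over a Fixed Core}
Fix a core $\pi_0$. In this section all segments and sites are nonspecial. By Lemma \ref{core}, $L(\m;\pi_0)=P\pi_0$ for a polynomial $P$ in the nonspecial segments, and we identify the representation with $P$. The same lemma shows that $\A_{<y}$ and $\A_\Delta$ are spanned by irreducibles. If $\rho=L(\m;\pi_0)\in\A_\Delta$, then
$$\rho^\Delta:=L(\Delta+\m;\pi_0)\in\Delta\rho+\A_\Delta .$$

\begin{lem}\label{irr}
Let $X=\nu^su(\delta,b)$ with $0\le s\le\hf$, and put $w=\frac{b+1}2-s$. If $\m$ has heights $\le w$ and does not contain $\nu^w\delta$, then $X\rtimes L(\m;\pi_0)$ is irreducible.
\end{lem}
Proof: Induct on $b$. Assume for the moment that
\begin{equation}\label{dual}
X\rtimes\pi_0\cong X^\vee\rtimes\pi_0.
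\end{equation}
We show that $X\times\lambda(\m)\rtimes\pi_0$ and $X^\vee\times\lambda(\m)\rtimes\pi_0$ are quotients of a standard module. By (G3), $X$ and $X^\vee$ commute with every segment of $\m$. So the two modules are isomorphic, and the case $b=1$ is clear.

Let $b>1$, and let $\nu^x\delta$ be the first segment of $X$. Then $X$ is a quotient of $\nu^x\delta\times X_1^\vee$, where $X_1=\nu^{1/2-s}u(\delta,b-1)$. The number $w$ attached to $X_1$ is $x$. Our module is a quotient of
$$\lambda(\m_{\geq x})\times\nu^x\delta\times X_1^\vee\times\lambda(\m_{<x})\rtimes\pi_0,$$
and induction applies. By Hermitian duality, the Langlands constituent of $X\rtimes L(\m;\pi_0)$ is both its only irreducible quotient and its only irreducible submodule. It occurs once, so the module is irreducible.

It remains to prove (\ref{dual}). It is trivial for $s=0$, and follows from Lemma \ref{transp} for $0<s<\hf$. For an end variable, change to the notation of Section 4, with $X=C$ and $s=0$. By (\ref{int}) it suffices to show that $C\rtimes\one$ is irreducible. For $b=0$ this follows from the first paragraph of the proof of Lemma \ref{core}.

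Let $b\geq1$, and let $Y$ be a constituent of $C\rtimes\one$ other than the Langlands quotient. In the chain
$$\Delta\times\sigma\rtimes\one\to\sigma\times\Delta\rtimes\one\to\sigma\times\Delta^\vee\rtimes\one\to\Delta^\vee\times\sigma\rtimes\one,$$
the first map has image $C\rtimes\one$, and the composite has zero or irreducible image. So $Y$ occurs in the kernel of the second or third map. Hence $Y\in\A_{<y}$, and either $\sigma$ divides $Y$ or $Y$ occurs in $C'$. By induction, multiplication by $\sigma$ preserves irreducibility in $\A_{<y}$, and $H_j$ is irreducible.

Let $c$ be the dimension of a maximal unipotent subgroup minus the Gelfand--Kirillov dimension. It is additive under induction, and $c(u(\delta,b))=\binom b2\deg\delta$. We must have $c(Y)\geq c(C)$. If $Y=\sigma Y_0$, then $Y_0$ has the coordinates of $\Delta$ and smaller height. So $Y_0=D(x,-x')\rtimes\one$, and $c(Y)=c(\sigma)<c(C)$. If $\sigma$ does not divide $Y$, it does not divide $BY$. Then $BY$ contains $H_j$, by (\ref{tri}), and
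$$c(B)+c(Y)\le c(H_j)=c(B)+c(C)-\deg\delta .$$
Both cases are impossible. $\Box$

\begin{cor}\label{strip}
The monomials with $m\geq0$ are irreducible, and every representation has nonnegative Laurent coefficients. An irreducible without poles is a monomial. Suppose an irreducible $\pi$ has no pole at any site $k$ with $y_k>y$. Then $\pi=X^l\pi'$, where $\pi'$ is irreducible of heights $\le y$ and $X^l$ is a product of variables of height $>y$. Multiplication by $X^l$ preserves irreducibility in heights $\le y$.
\end{cor}
Proof: By Lemma \ref{irr}, $T_k\rho$ is irreducible for every irreducible $\rho\in\A_\Delta$. This gives the first assertion, and clearing denominators gives the second. If $\pi\in\A_\Delta[\Delta]$ has no pole at $j$, it is a combination of the $T_k\rho$ by Lemma \ref{pole}. So it is one of them. Repeat this, starting from the greatest height. $\Box$

\begin{lem}\label{two}
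Let $b\geq1$ and let $\rho\in\A_\Delta$ be irreducible. Then $\sigma\rho^\Delta=C\rho+Y$, where $Y\in\A_\Delta$ is irreducible or zero.
\end{lem}
Proof: The equation holds with $Y\in\A_\Delta$, by (\ref{tri}). Since $C\rho$ is irreducible, $Y$ is a sum of irreducibles $Y_i$. Let $C^*$ be the class of $\nu^{1/2+s}u(\delta,b+1)$, so that $CC^*=\sigma E+H'$. The irreducible $E\rho$ is the Langlands constituent of $C^*\rho^\Delta$. So $\rho^*=C^*\rho^\Delta-E\rho$ is a sum of irreducibles. We compute
$$C\rho^*=H'\rho^\Delta+EY,\qquad \sigma\rho^*=H'\rho+C^*Y.$$
By Lemma \ref{irr}, $H'\rho^\Delta$ and the $EY_i$ are irreducible. The prime $C$ divides no nonempty sum of the $EY_i$. So $C$ times any constituent of $\rho^*$ contains $H'\rho^\Delta$. Hence $\rho^*$ is irreducible.

Put $\Delta^*=\nu^{y+2s}\delta$. Then $C^*\in\sigma\Delta^*+\A_{\Delta^*}$, and the second identity gives $\rho^*\in\Delta^*Y+\A_{\Delta^*}$. By Lemma \ref{core}, an irreducible of this form has $Y$ irreducible or zero. $\Box$

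\begin{lem}\label{single}
Suppose the only pole of the irreducible $\pi$ is at $j$, of order $r$. After multiplication by a sufficiently large product of variables other than $X_j$ and the end variables, $\pi$ is an integral combination of terms $X^m(X_j')^i$ with $m\geq0$ and $i\le r$. In the terms with $i=r$ we may assume that $m(j)=0$ and, if $s=0$, that $C$ does not occur.
\end{lem}
Proof: Apply Corollary \ref{strip} and Lemma \ref{pole}, and express $\Delta$ through $X_j'$. For $s>0$ use $\Delta=(X_j'+Q)/B$. For $s=0$ use $B^2\Delta=B(X_j'+Q)$. Here $B^2$ is an invertible monomial plus a multiple of $\sigma$, and $\sigma\Delta$ has no pole at $j$. Finally, (\ref{ex}) removes $X_j$ from the top terms. $\Box$

\medskip
By clearing the other poles, we see that the leading coefficient of any representation at a pole of order $r$ is divisible by $(V_j+H_j)^r$ modulo $X_j$. Apply this to a constituent of
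\begin{equation}\label{elem}
X^m(X_j')^r,\qquad m\geq0,\quad m(j)=0,\quad s>0.
\end{equation}
Its expansion is a subsum of that of (\ref{elem}), so it is the whole sum. Thus (\ref{elem}) is irreducible. For the same reason $X^mX_j'X_k'$ is irreducible when $j\neq k$ have the same $s>0$, $m\geq0$ and $m(j)=m(k)=0$.

By Lemma \ref{transp}, the results of this section for one generic line are statements about irreducible representations of general linear groups. After twisting by a small power of $\nu$, they hold for such representations on $\kappa+\Z$ as well.

\section{The Special Line}
In this section we place all special segments and special $X_k$ on $\kappa+\Z$, replacing them by their duals when necessary. Their exponents are then nonzero, of either sign.

Take orthonormal vectors $e_0$ and $e_x$, $x\in W$. Put $\epsilon(\nu^x\chi)=1$ if $\nu^x\chi\rtimes\one$ is reducible, and $-1$ otherwise. This sign changes with $\chi$ and with $x\mapsto x+1$. Define the \emph{weights}
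$$\nu^x\chi\mapsto e_x+\epsilon(\nu^x\chi)e_0,\qquad D(x,x')\mapsto e_x+e_{x'},\qquad \one\mapsto-\tfrac12\Big(e_0+\sum e_x\Big),$$
and give nonspecial segments weight $0$. By (\ref{pl}), $\ord\mu$ is the inner product of the weights. So weights extend additively to all constituents of induced modules. We write $(\Delta,\pi)$ for the inner product.

The weight $\gamma=\gamma_S$ of $D_S$ has $\gamma_x=\hf$ for $x\in S$ and $\gamma_x=-\hf$ otherwise. Also $\gamma_0+\hf\equiv|S|$ modulo $2$. The Plancherel factor of $\nu^x\chi\rtimes D_S$ has only simple poles \cite{hw}. This forces $\gamma_0=-\hf(-1)^{|S|}$.

For segments $\Delta,\Delta'$ with exponents $x,x'$, put
$$\Omega(\Delta,\Delta')=\sgn(x-x')\,(\Delta,\Delta'),\qquad\Omega(\Delta,D_S)=\sgn(x)\,(\Delta,D_S).$$
Extend $\Omega$ additively to Langlands parameters, and so to irreducible representations.

\begin{lem}\label{omega}
$\Omega(\sigma,\pi)\in I(\sigma,\pi)$, and $\Omega(\sigma,\tau)\in I(\sigma,\tau)$.
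\end{lem}
Proof: The Langlands constituent of $\sigma\rtimes\pi$ occurs once. So it lies in one layer of the Jantzen filtration of $M(z)$, say that of $z^k$, and $\ord\mu+2k\in I(\sigma,\pi)$. For a holomorphic family, $k$ is the multiplicity of this constituent in the cokernel over $\mathbb C[[z]]$. Hence $k$ can be computed on a product of segments and $D_S$, where it is the sum of the contributions of the rank one factors.

A factor contributes $0$ in the convergent direction, and so $-\ord\mu$ in the opposite direction. At equal exponents it contributes $-\hf\ord\mu$, by symmetry. Adding these gives $\Omega$. The second assertion has the same proof. $\Box$

\medskip
Let $R\subset\A$ be generated by the segments with coordinates in $W$. Its variables are the special $X_k$ with $|k|\le N$. Those with $|k|=N$ are called \emph{frozen}, and elements of $R$ have no poles there. There is one frozen variable $F_\delta$ for each $\delta$ with $a(\delta)<N$. Its parameter is the \emph{row} of all segments $\nu^x\delta$ in $W$. From now on we consider only representations whose special coordinates lie in $W$.

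Let $F=F_\delta$ and $a=a(\delta)$. By (G3), $F\times\Delta$ is irreducible for every segment in $W$. Direct summation shows that $\Omega(F,\Delta)$ is a linear form $\phi_F$ in the weight of $\Delta$. For $a\geq1$,
$$\phi_F(e_0)=0,\qquad \phi_F(e_x)=1_W(x+a)-1_W(x-a).$$
For $a=0$, $\phi_F(e_x)=0$ and $2\phi_F(e_0)=\epsilon(\nu^{\max W}\delta)-\epsilon(\nu^{\min W}\delta)$. So for $\pi=L(\m;S)$ the number $\Omega(F,\pi)-\phi_F(\pi)$ depends only on $S$. It equals
\begin{equation}\label{h}
h_F(S)=\left\{\begin{array}{ll}2\sum_{|x|>a/2}\sgn(x)\gamma_x&(a\geq1),\\[3pt]
\sum_{x}\sgn(x)\gamma_x+\epsilon(\nu^\kappa\delta)\gamma_0&(a=0).\end{array}\right.
\end{equation}
Exactly one $x\in W$ has $a/2<|x|<(a+1)/2$. Hence the numbers $h_F(S)$ together determine $S$. If they are prescribed for all $F_{\delta'}$ with $a(\delta')>a$, then $h_F$ has at most two possible values, and these differ by $2$.

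Call $\pi$ \emph{stable} if it is $F$-stable for every frozen $F$. By (\ref{int}) and Lemma \ref{omega}, $F$-stability and the value of $h_F$ pass from an $F$-stable $\pi$ to all constituents of any $\tau\rtimes\pi$. By Corollary \ref{stable}, a high power of a special $X_k$ makes all constituents $X_k$-stable. The other variables preserve this property.

\begin{lem}\label{tree}
If $\pi$ is $F_{\delta'}$-stable whenever $a(\delta')>a(\delta)$, then $I(F_\delta,\pi)$ has length at most $2$.
\end{lem}
Proof: Put $F=F_\delta$. Iterating $\pi\mapsto\pi^-$ preserves $\Lambda^-$ and $\phi_F$, and ends at an $F$-stable representation. So $\Lambda^--\phi_F(\pi)$ is one of the two possible values of $h_F$. The same holds for $\Lambda^+$. $\Box$

\begin{thm}\label{vac}
For each $S\subset W$ there is a core $v_S=L(\m_S;S)$, divisible by no variable, with the following properties. The modules $\tau\rtimes L(\m;v_S)$, with $\tau$ irreducible in $W$ and $\m$ nonspecial, are irreducible. They are exactly the stable representations. After the frozen variables are inverted, the $v_S$ form a basis of $\bigoplus_{S\subset W}R\,D_S$.
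\end{thm}
Proof: Let $R'$ be $R$ with the frozen variables inverted. The module $\bigoplus R'D_S$ has a $\Z$-basis of stable cores divided by frozen monomials. Those with a given $S$ span a nonzero $R'$-submodule $\K_S$. These are $2^N$ direct summands of a free module of rank $2^N$, so each has rank one. Since $R'$ is factorial, $\K_S=R'v_S$. Choose $v_S$ in $\K$ and not divisible by a frozen variable. Being part of a basis, it is not divisible by any other variable.

Now invert all the variables of $R$. Then $\K_S$ has a $\Z$-basis of cores stable for all of them, divided by monomials. The monomials permute this basis freely. As the rank is one, there is a single orbit. So, after a choice of sign, some $X^mv_S$ is irreducible and stable for all the variables. Here $m\geq0$. By Corollary \ref{stable}(b), $v_S$ has the same properties.

Suppose that $\Delta\rtimes v_S$ is reducible, with $\Delta$ in $W$ of least height. Then $b\geq1$, and $C'$ is an irreducible representation of a general linear group by Lemma \ref{two}. By Lemma \ref{transp}, $\sigma\Delta v_S=Cv_S+C'v_S$ has length two. So $Cv_S=\sigma Y$ with $Y\in R'v_S$. This is impossible, because $\sigma$ is a prime of $R'$ that does not divide $C$.

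Now (\ref{int}) and Lemma \ref{transp} show that all $\tau\rtimes L(\m;v_S)$ are irreducible and stable. If $\pi$ is stable, a frozen multiple of it is a combination of these, hence is one of them. Since no variable divides $v_S$, we get $\pi\in\A v_S$. So $\pi$ itself is one of them. $\Box$

\medskip
With Section 5 this gives the expansions of the Introduction. The $X^mv_S$ with $m\geq0$ are irreducible, so the coefficients are nonnegative. We call all the $X^mv_S$ monomials. By additivity each has a parameter $(\m,S)$, in which multiplicities may be negative, and this parameter determines it.

It remains to compute $\m_S$ and to define flips at the frozen sites. Let $\Delta_\delta=\nu^{x_0}\delta$ be the \emph{central} segment of the row $\delta$, the one with $|x_0|<\hf$. Let $\nu^{x_1}\delta$ be the segment of greatest height in the row. Put
$$\xi_{\delta,x}=\nu^{x+1/2}\delta+\nu^{x-1/2}\delta-\sum_{\delta'\sim\delta}\nu^x\delta',$$
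a formal parameter of weight $0$. Suppose $(\Delta_\delta,D_S)=-1$, and let $S'$ be the union of $S$ and the coordinates of $\Delta_\delta$. Define the flip at $F_\delta$ on such monomials by
\begin{equation}\label{ff}
(\m,S)\mapsto\Big(\m-\Delta_\delta-\sgn(x_0x_1)\sum\xi_{\delta,x},\ S'\Big).
\end{equation}
The sum is over the $x\in x_0+\hf+\Z$ between $x_0$ and $x_1$.

\begin{lem}\label{param}
The multiset $\m_S$ has no repetitions. Its part in the row $\delta$ is empty if $(\Delta_\delta,D_S)=0$. Otherwise it consists of the $\nu^x\delta$ in $W$ with $\sgn(xx_0)=-(\Delta_\delta,D_S)$.

Let $F=F_\delta$. When all other variables of $R$ are inverted, $\bigoplus RD_S$ is spanned by the monomials without a pole at $F$ and the elements $(w+f(w))/F$. Here $f$ is (\ref{ff}), and $w$ is any monomial with $F$-exponent $0$ on which $f$ is defined.
\end{lem}
Proof: Distinct segments with the same exponent are orthogonal. It follows that $\Omega(\xi_{\delta,x},\nu^{x\pm1/2}\delta)=\pm2$, and that $\Omega(\xi_{\delta,x},\cdot)$ vanishes on the other segments. Also $\Omega(\xi_{\delta,x},D_S)$ is $-2\sgn(x)(\Delta_\delta,D_S)$ if $|x|<\hf$, and zero otherwise. By Theorem \ref{vac}, all constituents $\tau$ of a product of segments have the same $\Omega(\tau,v_S)$. So $\Omega(\xi_{\delta,x},v_S)=0$. This gives $\m_S$ up to adding complete rows.

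The localized module has a basis of cores $\pi$ that are stable for the other variables, divided by monomials. Their parameters run once through all $(\m,S)$ in which $\nu^{x_1}\delta$ has nonnegative multiplicity. If $\pi$ is $F$-stable, it is a monomial without a pole at $F$. Otherwise $F\pi$ is a sum of two monomials with $F$-exponent $0$, by Lemma \ref{tree} and Corollary \ref{stable}.

These two monomials have the same weight and the same $\Omega(X_k,\cdot)$ for $X_k\ne F$. By (\ref{h}), they belong to a pair $S,S'$ as above. The flip preserves the weight, and it preserves $\Omega(\Delta,\cdot)$ for $\Delta\neq\nu^{x_1}\delta$. These data and $S'$ determine the second monomial. Indeed, if $\mathfrak n\neq0$ has weight $0$ and $\Delta$ has the least exponent in its support, then $\Omega(\Delta,\mathfrak n)=2\mathfrak n(\Delta)\ne0$. So $\pi=(w+f(w))/F$.

Let $t(S)$ be the multiplicity of $\nu^{x_1}\delta$ in $\m_S$. The parameters with smaller multiplicity must belong to such binomials. The binomials of one pair $S,S'$ form a single orbit under the inverted variables. So $t(S)=0$ if $(\Delta_\delta,D_S)=0$. For a pair we get $t(S)+t(S')\le1$, with equality exactly when its binomials lie in the module. If the row has two or more segments, equality follows from the first paragraph, since multiplicities are nonnegative.

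Finally let $F=\Delta_\delta$ and $(F,D_S)=-1$. Neither $M$ nor $M'$ vanishes identically at $z=0$, so $I(F,D_S)$ is not a point. Thus $FD_S=L(F;S)+Y$, where the segments of $Y$ are central and different from $F$. Suppose such a segment $\Delta'$ occurs $k$ times in $Y$ and has positive exponent. Then $\Omega(\Delta',D_S)$ is the left end of $I(\Delta',D_S)$, while
$$\Omega(\Delta',Y)=\Omega(\Delta',F)+\Omega(\Delta',D_S)-2k.$$
So $k=0$ by (\ref{int}). A negative exponent is symmetric. Hence $Y=D_{S'}$.

Let $\theta(P)$ be the part of $FP$ on which $h_F=h_F(S')$; this value is the same for all pairs. The map $\theta$ is $R$-linear. Modulo $F$, its image contains the $2^{N-2}$ independent elements $D_{S'}$. After localization, this image has one generator for each pair whose binomials lie in the module. So equality holds for all $2^{N-2}$ pairs. $\Box$

\section{Representations with Simple Poles}
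Order the sites with $s<\hf$ as follows. The nonfrozen sites come first, by increasing $y_j$. The frozen sites follow, by increasing $a(\delta)$. Ties are broken in any fixed way.

\begin{lem}\label{split}
Let $\pi$ be irreducible, with at most simple poles at the nonfrozen sites. If $\pi$ has no pole, it is a monomial. Otherwise let $j$ be its last pole. Then
$$X_j\pi=\pi_1+\pi_2,\qquad f_j(\overline{\pi_1})=\overline{\pi_2}\neq0.$$
The $\pi_i$ and the $X_j\pi_i$ are irreducible. The poles of $\pi_i$ precede $j$, and $X_j$ does not divide $\pi_i$.
\end{lem}
Proof: An $F$-stable representation has no pole at $F$, since multiplying it by the other variables gives a sum of monomials with $m\geq0$. If $\pi$ is not stable, let $F$ be the last frozen variable for which stability fails. By Lemma \ref{tree} and Corollary \ref{stable}, $F\pi=\pi^-+\pi^+$ with both terms $F$-stable. If $F$ divided one term, it would divide both, and $\pi$ would be reducible by Corollary \ref{stable}(b). So $F$ is the last pole. The two terms have different values of $h_F$, so Lemma \ref{param} gives the matching by $f_j$.

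If $\pi$ is stable, write it as $\tau\rtimes L(\m;v_S)$ and apply Section 5 to the factor containing $j$. By Corollary \ref{strip} and Lemma \ref{pole}, this factor is a combination of the irreducibles $X^lZ^k\rho$ and $X^lZ^k\rho^\Delta$. So it is one of the latter. By Lemma \ref{two}, $\sigma$ times it equals
$$X^lZ^kC\rho+X^lZ^kY.$$
If $\sigma$ divided one term, it would divide $\rho$ and $Y$, and there would be no pole. Irreducibility follows from Lemma \ref{irr}. The exponent of $C$ separates the two terms, and their sum is divisible by $V_j+H_j$ modulo $X_j$. This gives the matching. $\Box$

\begin{thm}\label{glue}
Let $\mathcal S$ be the smallest set of sums of monomials with the following two properties.
\begin{enumerate}
\item[(1)] $\mathcal S$ contains every $X^mv_S$ with $m\geq0$.
\item[(2)] If the poles of $P_1,P_2\in\mathcal S$ precede $j$, and $f_j(\overline{P_1})=\overline{P_2}\ne0$, then $(P_1+P_2)/X_j\in\mathcal S$.
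\end{enumerate}
Then $\mathcal S$ is the set of expansions of the irreducible representations with special coordinates in $W$ and at most simple poles. The Langlands parameter of each is the parameter of its monomial of greatest norm.
\end{thm}
Proof: By Lemma \ref{split}, all these expansions lie in $\mathcal S$. Conversely, let $P_1$ and $P_2$ in (2) be irreducible, and put $P=(P_1+P_2)/X_j$.

Let $j$ be frozen. By Lemma \ref{param}, $P$ times a product of other variables lies in $\K$. So $P\in\K$. The $P_i$ are $X_j$-stable by the previous proof, and their intervals differ by $2$. Corollary \ref{stable}(b) shows that $P$ is irreducible.

Let $j$ be nonfrozen. Then the $P_i$ are stable, and we work in the factor containing $j$. If $s=0$, exchange the $P_i$ if necessary so that $C$ occurs in $P_1$. By Corollary \ref{strip} and Lemma \ref{pole}, $P_1=X^lZ^kC\rho$ and $P_2=X^lZ^kY'$, with $\rho,Y'\in\A_\Delta$ irreducible. Take $Y$ from Lemma \ref{two}. Then $\overline Y=\overline{Y'}$, so $Y-Y'\in\sigma\A_\Delta$. This ideal is spanned by irreducibles, and contains neither $Y$ nor $Y'$. So $Y=Y'$ and $P=X^lZ^k\rho^\Delta$.

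The last assertion follows by clearing denominators and taking the Langlands constituent. $\Box$

\section{The Signature of the Invariant Form}
We use three standard facts. A form induced from nondegenerate Hermitian forms is definite exactly when they are. Unitarity is constant along a continuous family of irreducible Hermitian induced modules. All constituents of a limit of unitary ones are unitary.

We also use the Witt group of modules with a nondegenerate invariant form. It is free abelian on the Hermitian irreducibles, each with a chosen form, and it is compatible with induction. We choose the positive form on the unitary ones.

For a site $k=(\delta,b,s)$ with $s<\hf$, put $U_k=\nu^su(\delta,b)\times\nu^{-s}u(\delta,b)$. It is unitary, and its class is $X_k^2$. In this section $j=(\delta,b,s)$, $u=u(\delta,b)$ and $e_j(m)=\sum_{t>s}m(\delta,b,t)$. All sites have size at most $N$.

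\begin{lem}\label{u1}
Let the core $\pi_0$ be stable for all nonfrozen variables of $R$. Let $m\geq0$ be supported on nonspecial sites of size less than $N$. Then $X^m\pi_0$ is unitary. In particular $v_S$ is unitary.
\end{lem}
Proof: Let $\rho$ be a unitary core and $j$ a special site. By Lemma \ref{irr}, $\nu^tu\rtimes\rho$ is irreducible for $0\le t<s$. So the constituents of $X_j\rho$ are unitary. Hence so are those of $X^lD_S$, for every special $l\geq0$.

Let $U$ be a large product of the $U_k$, with $k$ special and nonfrozen. Then $U\rtimes\pi_0$ is irreducible and is an integral combination of such $X^lD_S$. So it is a constituent of one of them, and $\pi_0$ is unitary. Now move the exponent of each factor of $X^m$ to $0$. The module stays irreducible, by Corollary \ref{strip} and the stability of $\pi_0$. $\Box$

\begin{lem}\label{u2}
Let $|j|<N$, $0<s<\hf$, $m\geq0$, $m(j)=0$ and $r\geq1$. Then $X^m(X_j')^rv_S$ is unitary if and only if $r=1$ and $e_j(m)$ is even.
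\end{lem}
Proof: Put $\beta=1-s$. All the modules below are irreducible, by Corollary \ref{strip}, (\ref{elem}), Lemma \ref{transp} and Theorem \ref{vac}. If $r\geq2$, the module is induced from $\nu^\beta u\times\nu^{-\beta}u$ and a Hermitian module. So it is not unitary, by (G1).

Let $r=1$. Move every factor of $X^m$ to exponent $0$, except the $e_j(m)$ factors $\nu^tu$ with $t>s$. Move those to a common $t\in(s,\hf)$. Remove the unitary factors, and remove the $\nu^tu$ in pairs. We are left with
$$\nu^\beta u\rtimes v_S\qquad\text{or}\qquad\nu^\beta u\times\nu^tu\rtimes v_S .$$
The first is unitary, since $\beta$ can move to $0$. The second is not, since $t$ can move to $\beta$. $\Box$

\begin{lem}\label{u3}
Let $|j|<N$, $s=0$, $m\geq0$ and $m(j)=0$.
\begin{enumerate}
\item[(a)] If $e_j(m)$ is even, all constituents of $X^mX_j'v_S$ are unitary.
\item[(b)] If $e_j(m)$ is odd and $X^m$ has no end variable, then $X^mX_j'v_S$ is irreducible and not unitary.
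\item[(c)] A constituent of $X^m(X_j')^2v_S$ with a double pole is not unitary.
\end{enumerate}
\end{lem}
Proof: Part (a) is a limit of Lemma \ref{u2}. In (b) the expansion consists of two monomials, each with a pole. A single monomial is a unit modulo $X_j$, so it is not divisible by the zero divisor $V_j+H_j$. Hence the module is irreducible, and we can deform it to the case of Lemma \ref{u2}.

For (c), put $\Theta=\nu u\times\nu^{-1}u$ and $\rho=X^mv_S$. Modulo $X_j$ we have $(V_j+H_j)^2\equiv2V_j(V_j+H_j)$. So the leading coefficient at any double pole is even and invariant under $f_j$. It follows that exactly one constituent $\pi$ of $\Theta\rtimes\rho$ has a double pole. Let $\Theta_1$ be the constituent of $\Theta$ such that $\Theta_1\rtimes\rho$ contains $\pi$. By uniqueness, $\Theta_1$ is Hermitian.

Consider the coefficient of the monomial $Y=\overline{X^mV_jH_j}\,v_S$ in the Witt class of $u\times u\times\Theta_1\rtimes\rho$. The other constituents of $\Theta_1\rtimes\rho$ contribute only monomials divisible by $X_j$. So if $\pi$ is unitary, this coefficient is $\pm2$.

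On the other hand, let $V$ and $H$ be the two representations in (G2). The character of $u\times u\times\Theta$ is
$$(\nu^{1/2}V+\nu^{1/2}H)\times(\nu^{-1/2}V+\nu^{-1/2}H).$$
Only the two mixed products give rise to $Y$. After a small twist, the remark following (\ref{elem}) shows that they are irreducible. Their parameters are not symmetric, so they are not Hermitian. They therefore contribute nothing to the Witt class of $u\times u\times\Theta_1$. The coefficient of $Y$ is $0$, a contradiction. $\Box$

\medskip
\noindent Proof of Theorem \ref{main}: The nonspecial sites in the expansion of $\pi$ have size less than $N$. We work with all irreducibles that have this property and have their special coordinates in $W$. Multiplication by $X_k^2$ changes no parity.

\emph{Necessity.} Suppose that $\pi$ is unitary and that a condition fails at $j$. Let $r$ be the order of the pole. Choose a monomial with $m(j)=-r$, and with $e_j(m)$ odd if $r=1$. After each unitary induction below, we keep a constituent containing the resulting monomial.

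If $s=0$, we make two preparations. First, inducing with $u$ reduces us to $r\le2$. Second, let $r=1$ and let $k=(\delta',b',\hf)$. For $t,t'$ slightly less than $\hf$, the module $\nu^tu(\delta',b')\times\nu^{t'}u(\delta',b')\rtimes\pi$ is irreducible by Lemma \ref{transp}. It is unitary for $t=t'$. So the constituents of $X_kX_{\delta',b',t'}\pi$ are unitary. This operation switches the exponent of $X_k$ and keeps the parity of $e_j$. It also keeps the pole, since $X_j$ divides at most one term of $X_k^2=V_k+H_k$. We use it to arrange that the end variables of our monomial are exactly those of $V_j$.

Now induce with a large product of the $U_k$, $k\neq j$. By Theorem \ref{vac} and Lemma \ref{single}, we reach a unitary constituent of some $X^m(X_j')^rv_S$ with a pole of order $r$. If $r=1$, then $e_j(m)$ is odd. If also $s=0$, then $X^m$ does not involve $C$. Our monomial is then $\overline{X^mV_j}X_j^{-1}v_S$, so $X^m$ has no end variable. In every case we contradict Lemma \ref{u2} or Lemma \ref{u3}.

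\emph{Sufficiency.} Suppose (i) and (ii) hold, and induct on the number of poles. If there are none, apply Lemma \ref{u1}. Otherwise take $j$, $\pi_1$ and $\pi_2$ from Lemma \ref{split}. The constituents of $U_j\rtimes\pi$ are $X_j\pi_1$ and $X_j\pi_2$. They are distinct, they satisfy (i) and (ii), and they have fewer poles. So they are unitary, and $U_j\rtimes\pi$ is their orthogonal sum. Up to an overall sign, its Witt class is
$$X_j(\pi_1+\eta\pi_2),\qquad\eta=\pm1 .$$
We must show that $\eta=1$.

Let $U$ be a large product of the $U_k$ with $k\ne j$. All constituents of $U\rtimes\pi$ are unitary. If $j$ is frozen, this follows from Lemma \ref{u1}. If $j$ is not frozen, it follows from Lemmas \ref{single}, \ref{u1}, \ref{u2} and \ref{u3}(a), by (ii). So the Witt class of $U\rtimes\pi$ is an integral combination $P\in\K$ of unitary representations. Computing the Witt class of $U\times U_j\rtimes\pi$ in both orders gives
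$$UX_j(\pi_1+\eta\pi_2)=X_j^2P.$$
The module $\K$ is free over $\A$, and $X_j$ is a prime not dividing the class of $U$. So $X_j$ divides $\pi_1+\eta\pi_2$. It also divides $\pi_1+\pi_2$, and it does not divide $2\pi_1$. Hence $\eta=1$. The form on $U_j\rtimes\pi$ is definite, and $\pi$ is unitary. $\Box$

\medskip
For Corollary \ref{intro}, note that each pair $(\delta,b)$ carries exactly one special site, so (ii) is automatic for a core. For the second assertion, Lemma \ref{transp} shows that $\nu^tu\rtimes\pi$ is irreducible for all but finitely many $t$. Its expansion is that of $\pi$ multiplied by $X_{\delta,b,t}$. This changes the parity in (ii) exactly at the sites $(\delta,b,s)$ with $s<t$.

\begin{thebibliography}{99}
\bibitem{altv} J. Adams, M. van Leeuwen, P. Trapa, D. Vogan, Unitary representations of real reductive groups, Ast\'erisque 417 (2020).
\bibitem{ang} E. Angelopoulos, $\overline{SO}_0(3,2)$: linear and unitary irreducible representations, in Quantum Theory, Groups, Fields and Particles, Reidel, 1983.
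\bibitem{am} H. Atobe, A. M\'inguez, Unitary dual of $p$-adic split $SO_{2n+1}$ and $Sp_{2n}$: the good parity case (and slightly beyond), arXiv:2505.09991.
\bibitem{br} A. I. Badulescu, D. Renard, Unitary dual of $GL(n)$ at archimedean places and global Jacquet--Langlands correspondence, Compos. Math. 146 (2010).
\bibitem{barbasch} D. Barbasch, The unitary spherical spectrum for split classical groups, J. Inst. Math. Jussieu 9 (2010).
\bibitem{dv} D. Davis, K. Vilonen, Unitary representations of real groups and localization theory for Hodge modules, arXiv:2309.13215.
\bibitem{ehw} T. Enright, R. Howe, N. Wallach, A classification of unitary highest weight modules, Progr. Math. 40 (1983).
\bibitem{fz} S. Fomin, A. Zelevinsky, Cluster algebras I, J. Amer. Math. Soc. 15 (2002).
\bibitem{hjllz} A. Hazeltine, D. Jiang, B. Liu, C.-H. Lo, Q. Zhang, On the complementary Arthur representations and unitary dual for $p$-adic classical groups, arXiv:2505.11381.
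\bibitem{he1} H. He, Restrictions of the complementary series of the universal covering of the symplectic group, arXiv:math/0609430.
\bibitem{he2} H. He, Certain induced complementary series of the universal covering of the symplectic group, arXiv:1005.5210.
\bibitem{hw} R. Herb, J. Wolf, The Plancherel theorem for general semisimple groups, Compos. Math. 57 (1986).
\bibitem{hel} D. Hernandez, B. Leclerc, Cluster algebras and quantum affine algebras, Duke Math. J. 154 (2010).
\bibitem{hl} R. Howe, S. T. Lee, Degenerate principal series representations of $GL_n(\mathbb C)$ and $GL_n(\R)$, J. Funct. Anal. 166 (1999).
\bibitem{kkko} S.-J. Kang, M. Kashiwara, M. Kim, S.-j. Oh, Simplicity of heads and socles of tensor products, Compos. Math. 151 (2015); Monoidal categorification of cluster algebras, J. Amer. Math. Soc. 31 (2018).
\bibitem{knapp} A. Knapp, Representation Theory of Semisimple Groups, Princeton, 1986.
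\bibitem{lm} E. Lapid, A. M\'inguez, Geometric conditions for $\Box$-irreducibility of certain representations of the general linear group over a non-archimedean local field, Adv. Math. 339 (2018).
\bibitem{lmt} E. Lapid, G. Mui\'c, M. Tadi\'c, On the generic unitary dual of quasisplit classical groups, Int. Math. Res. Not. (2004).
\bibitem{mw} C. M\oe glin, J.-L. Waldspurger, Le spectre r\'esiduel de $GL(n)$, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem{puk} L. Puk\'anszky, The Plancherel formula for the universal covering group of $SL(R,2)$, Math. Ann. 156 (1964).
\bibitem{sahi} S. Sahi, Unitary representations on the Shilov boundary of a symmetric tube domain, Contemp. Math. 145 (1993).
\bibitem{speh} B. Speh, The unitary dual of $GL(3,\R)$ and $GL(4,\R)$, Math. Ann. 258 (1981).
\bibitem{tadic} M. Tadi\'c, Classification of unitary representations in irreducible representations of general linear group (non-archimedean case), Ann. Sci. \'Ecole Norm. Sup. 19 (1986).
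\bibitem{vogan} D. Vogan, The unitary dual of $GL(n)$ over an archimedean field, Invent. Math. 83 (1986).
\bibitem{wolf} J. Wolf, Unitary representations on partially holomorphic cohomology spaces, Mem. Amer. Math. Soc. 138 (1974).
\end{thebibliography}
\end{document}
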